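\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\nm}[1]{[\![#1]\!]}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
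\newtheorem*{problem*}{Problem}

\begin{document}

\title[Short-range perturbations and the a.c.\ spectrum]{Short-range perturbations can destroy the absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\geq2$, and let $w\geq0$ be an arbitrary bounded non-integrable function on $\R^d$, for example $w=(1+|x|)^{-d}$. We construct a smooth potential $v_0$ tending to zero at infinity and a perturbation $0\leq v\leq w$ such that $H_0=-\Delta+v_0$ is unitarily equivalent to $-\Delta$, while the spectrum of $H_0+v$ is purely singular continuous. This solves in the negative Yafaev's problem on the existence of wave operators for short-range perturbations of an arbitrary bounded background, in the whole range of exponents between the smooth and the trace class theories. It also shows that the trace class condition $w\in L^1(\R^d)$ is necessary and sufficient for the stability of the absolutely continuous spectrum. The proof relies on a multichannel resonator built from weak potentials.
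\end{abstract}

\maketitle

\section{Introduction}\label{sec.a}

\subsection{Two methods and two exponents}
Consider the operators
\begin{equation}
H_0=-\Delta+v_0(x),\qquad H=H_0+v(x)
\label{a1}
\end{equation}
in $L^2(\R^d)$, where $v_0$ and $v$ are real and bounded and
\begin{equation}
|v(x)|\leq C\jx^{-\rho},\qquad \jx=(1+|x|^2)^{1/2}.
\label{a2}
\end{equation}
Let $P_0^{\rm(ac)}$ be the projection onto the absolutely continuous (a.c.) subspace of $H_0$. Scattering theory offers two ways to prove that the wave operators
$$
W_\pm(H,H_0)=\slim_{t\to\pm\infty}e^{iHt}e^{-iH_0t}P_0^{\rm(ac)}
$$
exist and are complete. The trace class method requires $\rho>d$, but it works for every bounded $v_0$; see \cite{BY}. The smooth method requires only the short-range condition $\rho>1$. However, it depends on a spectral analysis of $H_0$, which is available for special backgrounds, such as periodic or regular long-range ones.

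It is natural to ask which theorems can be carried from one framework to the other. For instance, A.~Pushnitski and D.~Yafaev \cite{PY} found a smooth counterpart of a trace class theorem of R.~S.~Ismagilov \cite{Isma}. The basic question of this kind was posed by Yafaev; see \cite[Section~2]{Y1} and also \cite{Y2}.

\begin{problem*}
Let \eqref{a2} hold with $\rho>1$. Do the wave operators for the pair \eqref{a1} exist for every bounded $v_0$?
\end{problem*}

Yafaev regarded this as a test of whether the two methods can be unified, and he expected a negative answer. To the best of our knowledge, the problem has remained open for all $d\geq2$ and all $\rho\in(1,d]$.

\subsection{The trace class condition is necessary}
We show that the answer is negative for all these exponents, including $\rho=d$. In fact, the failure occurs for every non-integrable majorant, and the whole a.c.\ spectrum disappears.

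\begin{theorem}\label{thm.a}
Let $d\geq2$, and let $w\geq0$ be a bounded measurable function on $\R^d$ with $w\notin L^1(\R^d)$. Then there exist a function $v_0\in C^\infty(\R^d)$, tending to zero at infinity with all its derivatives, and a function $v$ with $0\leq v\leq w$ such that:
\begin{enumerate}[\rm (i)]
\item the operator $H_0=-\Delta+v_0$ is unitarily equivalent to $-\Delta$;
\item the spectrum of $H=H_0+v$ is purely singular continuous.
\end{enumerate}
If $w=\jx^{-d}$, then $v$ can be chosen smooth and radial, with $\nabla^lv(x)=o(|x|^{-d-l})$ for all $l\geq0$.
\end{theorem}

For this pair, $e^{iHt}e^{-iH_0t}f$ has no limit as $t\to+\infty$ or $t\to-\infty$ unless $f=0$. Indeed, a limit would be a non-zero a.c.\ vector of $H$.

The construction also controls the coupling constant. One can arrange that $H_0+gv$ is purely a.c.\ for almost every $g\geq0$ and purely singular continuous for a dense $G_\delta$ set of $g$ (Corollary~\ref{cor.g}).

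\subsection{A multichannel resonator}
Let us describe the mechanism informally. We surround the origin with a long tube, closed at both ends by slightly transparent mirrors. The walls and the mirrors are made of weak potentials. The tube carries about $N\gg1$ transverse modes, or channels, and each channel has an equidistant series of narrow resonances. We tune the mirrors so that, in the presence of $v$, the resonances of all channels lie on one lattice whose spacing is much larger than their width. Then the spectral measure of $H$ is concentrated near this lattice.

Removing $v$ changes the phase of the channel with longitudinal momentum $k$ by $2^{-d}(Nk)^{-1}\int v\,dx$. Only the integral of $v$ enters here, however thinly $v$ is spread. If this integral is large, the shifts of different channels differ by many lattice spacings. The resonances of $H_0$ then overlap, and the resonator becomes almost invisible in the spectral measure. Theorem~\ref{thm.a} is obtained by repeating this step on a sequence of scales.

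The channels can be treated separately for the following reason. The resonator adds to the free resolvent a sum of rank one operators, and the pair products of these operators, taken with the weight $v$, are negligible. So their sum behaves like a direct sum. This is the principle behind \cite{Isma,PY}. Here the number of channels tends to infinity, and the smallness of the pair products holds only on average, so we need a different proof.

\subsection{Comparison with earlier results}
In the abstract theory, the Weyl--von Neumann--Kuroda theorem \cite{Ku} shows that the trace class in the Kato--Rosenblum theorem cannot be replaced by a larger normed ideal. The perturbations in that theorem are non-local. Theorem~\ref{thm.a} is an analogue in which both operators are Schr\"odinger operators.

The known examples where a decaying potential destroys the a.c.\ spectrum use perturbations that are not short-range. This applies to the sparse potentials of D.~Pearson \cite{Pe}, to the one-dimensional example of Y.~Last \cite{La}, which has a non-trivial background, and to the recent counterexample of S.~Becker and M.~Yang \cite{BeYa} to Simon's $L^2$ conjecture. For a short-range perturbation to matter, the a.c.\ states of $H_0$ have to escape slowly. Operators with a.c.\ spectrum and slow transport were found by A.~Kiselev and Y.~Last \cite{KL} and, by separation of variables, by J.~Bellissard and H.~Schulz-Baldes \cite{BSB}.

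We borrow the use of separable potentials from \cite{BSB}, the separation of scales from \cite{Pe}, and the Baire category argument from B.~Simon \cite{Si}. Our mirrors exploit the fact that a rapidly oscillating reflection coefficient corresponds to a small potential, which is familiar from the long-time asymptotics for integrable equations \cite{DZ}.

The method gives no rate of decay for $v_0$. We also do not know whether the spectrum of $H$ can be made pure point, as it is in \cite{Ku}.

\subsection{The structure of the paper}
Section~\ref{sec.b} contains auxiliary facts on spectral measures and resolvents. The main results are stated in Section~\ref{sec.c}, together with Theorem~\ref{thm.step}, which describes one step of the construction. The resonator is built in Section~\ref{sec.d} and is used in Section~\ref{sec.e} to prove Theorem~\ref{thm.step}. The steps are put together in Section~\ref{sec.f}.

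\section{Spectral measures and boundary values of resolvents}\label{sec.b}

\subsection{Notation}
Let $\calV$ be the class of bounded non-negative Borel functions, in any dimension. For $V\in\calV$ we set
$$
A_V=-\Delta+V,\qquad R_V(z)=(A_V-z)^{-1}.
$$
Thus $R_0$ is the resolvent of $-\Delta$. We denote by $\mu_{V,f}$ the spectral measure of $A_V$ for a vector $f$. The norm of a measure is its total variation, and
\begin{equation}
\|\mu_{V,f}-\mu_{V,f'}\|\leq(\|f\|+\|f'\|)\|f-f'\|.
\label{b0}
\end{equation}
If $V\in\calV$ has compact support, then $A_V$ is purely a.c.\ and $W_\pm(A_V,-\Delta)$ are unitary; see \cite{RS}.

We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and use the rotation invariant norms $\|V\|_{C^m}=\max_{l\leq m}\sup|\nabla^lV|$. We fix a smooth function $\eta:\R\to[0,1]$ with $\eta(t)=1$ for $t\leq1$ and $\eta(t)=0$ for $t\geq2$, and put $\eta_\ell(x)=\eta(|x|/\ell)$.

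Throughout, $\Lambda\subset(0,\infty)$ is a compact interval. For an operator valued function $Y$ on $\Lambda$ we set
$$
\nm{Y}=\int_\Lambda\min\{1,\|Y(\lambda)\|\}\,d\lambda.
$$
This quantity satisfies the triangle inequality and describes convergence in measure. A family of functions is \emph{bounded in measure} if the measure of the set $\{\|Y\|>s\}$ tends to zero as $s\to\infty$ uniformly over the family. Multiplication by such a family preserves convergence to zero in measure. We use the same terms on the product of $\Lambda$ with a probability space.

\subsection{Boundary values}
We need the following known result; see \cite[Section~3 and Appendix~C]{AENSS}.

\begin{proposition}\label{weak}
Let $A$ be self-adjoint, and let $B_1$, $B_2$ be Hilbert--Schmidt operators. Then the limit $Y(\lambda)=B_1^*(A-\lambda-i0)^{-1}B_2$ exists in the Hilbert--Schmidt norm for a.e.\ $\lambda$, and
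$$
|\{\lambda:\|Y(\lambda)\|_2>s\}|\leq Cs^{-1}\|B_1\|_2\|B_2\|_2
$$
with an absolute constant $C$.
\end{proposition}

A \emph{weight} is a compactly supported function $\varrho\in\calV$. By the Feynman--Kac formula, the kernel of $e^{-sA_V}$ is non-negative and is dominated by the free heat kernel. In particular, $\|e^{-A_V}\varrho\|_2\leq C\|\varrho\|_{L^2}$. Hence the identity
\begin{equation}
R_V(z)=\int_0^2e^{s(z-A_V)}\,ds+e^{2z}e^{-A_V}R_V(z)e^{-A_V}
\label{b1}
\end{equation}
shows that the norm limit
$$
G_V(\lambda)=\varrho R_V(\lambda+i0)\varrho
$$
exists for a.e.\ $\lambda$.

We write $V_n\Rightarrow V$ if the functions $V_n\in\calV$ are uniformly bounded, $V_n\to V$ pointwise, and $\|\mu_{V_n,f}-\mu_{V,f}\|\to0$ for all $f$. By \eqref{b0}, it suffices to check the last condition on a dense set.

\begin{lemma}\label{meas}
\begin{enumerate}[\rm (i)]
\item The functions $G_V$ are bounded in measure on $\Lambda$, uniformly in $V\in\calV$ and in weights with $\|\varrho\|_{L^2}+\|\varrho\|_\infty\leq C$.
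\item If $V_n\Rightarrow V$, then $\nm{G_{V_n}-G_V}\to0$ for every weight.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{b1} and Proposition~\ref{weak}.

In (ii), the Feynman--Kac formula and dominated convergence give $\|(e^{-sA_{V_n}}-e^{-sA_V})\varrho\|_2\to0$ for $s>0$. So the contribution of the first term in \eqref{b1} converges in norm. In the second term we replace both $e^{-A_{V_n}}\varrho$ and $e^{-A_V}\varrho$ by one operator of finite rank. By Proposition~\ref{weak}, the error can be made arbitrarily small in measure for all large $n$. There remain finitely many matrix elements of $R_{V_n}-R_V$. They are Cauchy integrals of measures whose total variations tend to zero. By Kolmogorov's weak type inequality, their boundary values tend to zero in measure.
\end{proof}

\subsection{Separable potentials}
We write $x=(x_1,y)$, where $y=(x_2,\dots,x_d)$.

\begin{lemma}\label{sep}
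\begin{enumerate}[\rm (i)]
\item Let $q\in\calV$ be a compactly supported function on $\R$. Let $B_n\in\calV$ be uniformly bounded functions on $\R^{d-1}$ which converge pointwise to $B$. Then $q(x_1)+B_n(y)\Rightarrow q(x_1)+B(y)$.
\item Let $V=q_1(x_1)+\dots+q_d(x_d)$, where all $q_i\in\calV$ have compact supports. Then $\eta_\ell V\Rightarrow V$ as $\ell\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For two vectors of the form $f_1(x_1)f_2(y)$, the mixed spectral measure is a convolution $\varphi*\mu_n$. Here $\varphi\in L^1(\R)$, because $A_q$ is a.c., and $\mu_n$ is a mixed spectral measure of $A_{B_n}$. We have to check that $\varphi*\mu_n$ converges in $L^1$ to the corresponding function for $B$. By polarization, linearity and density, we may assume that $\mu_n\geq0$ is the spectral measure of a fixed vector and that $\varphi\geq0$ is continuous and compactly supported. By strong resolvent convergence, the measures $\mu_n$ converge weakly. So the functions $\varphi*\mu_n$ converge pointwise and have the same integral as their limit. Scheff\'e's lemma completes the proof.

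(ii) The operator $W=W_+(A_V,-\Delta)$ is a tensor product of one-dimensional wave operators, so it is unitary. Let $\wh f\in C_0^\infty(\R^d)$ vanish near the coordinate hyperplanes. By non-stationary phase, $\|Ve^{it\Delta}f\|$ is integrable in $t$. For $W_\ell=W_+(A_{\eta_\ell V},-\Delta)$ we have
$$
W_\ell f=f+i\int_0^\infty e^{itA_{\eta_\ell V}}\eta_\ell Ve^{it\Delta}f\,dt,
$$
and so $W_\ell f\to Wf$ by dominated convergence. By the intertwining property, $\mu_{\eta_\ell V,W_\ell f}=\mu_{0,f}=\mu_{V,Wf}$. Now \eqref{b0} gives the required convergence on the dense set of vectors $Wf$.
\end{proof}

\section{Main results}\label{sec.c}

\subsection{Spectral types}
From now on $d\geq2$, and $\gm$ is a Borel probability measure on the half-line $[0,\infty)$ of coupling constants.

\begin{theorem}\label{thm.main}
Let $w\in\calV$, $w\notin L^1(\R^d)$. Let $\calS\subset[0,\infty)$ be a finite or countable set with $\gm(\calS)=0$. Then there exist non-negative functions $v_0,\sigma\in C^\infty(\R^d)$ with arbitrarily small supremum norms such that $\sigma$ is radial,
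\begin{equation}
\nabla^lv_0(x)=o(1),\qquad\nabla^l\sigma(x)=o(|x|^{-l}),\qquad|x|\to\infty,
\label{c1}
\end{equation}
for all $l\geq0$, and the operators $H_g=-\Delta+v_0+g\sigma w$ have the following properties:
\begin{enumerate}[\rm (i)]
\item For $\gm$-a.e.\ $g$, the operator $H_g$ is unitarily equivalent to $-\Delta$.
\item For all $g$ in a $G_\delta$ set containing $\calS$, the spectrum of $H_g$ is purely singular continuous.
\end{enumerate}
\end{theorem}

By Weyl's theorem, all these operators have the spectrum $[0,\infty)$. Theorem~\ref{thm.a} is the case $\gm=\delta_0$, $\calS=\{1\}$, $v=\sigma w$. The choice $\gm=\delta_1$, $\calS=\{0\}$ shows that a negative perturbation can have the same effect. Taking $d\gm=(d\delta_0+e^{-g}dg)/2$ and the positive rationals for $\calS$, we obtain

\begin{corollary}\label{cor.g}
In Theorem~$\ref{thm.a}$ one can require in addition that $H_0+gv$ be unitarily equivalent to $-\Delta$ for Lebesgue almost every $g>0$ and be purely singular continuous for a dense $G_\delta$ set of $g>0$.
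\end{corollary}

The next statement is the complete answer to Yafaev's problem.

\begin{corollary}\label{cor.crit}
For $w\in\calV$ the following conditions are equivalent:
\begin{enumerate}[\rm (i)]
\item $w\in L^1(\R^d)$.
\item The wave operators exist for all pairs \eqref{a1} with $v_0\in L^\infty$ and $|v|\leq w$.
\item The a.c.\ spectra of $H_0$ and $H$ coincide for all such pairs.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is classical. By the heat kernel bound, the products of $|v|^{1/2}$ with the spectral projections of $H_0$ and $H$ on bounded intervals are Hilbert--Schmidt. The two operators have the same domain, so Birman's theorem \cite[Theorem~XI.10]{RS} applies. Since the class of pairs in (ii) is symmetric in $H_0$ and $H$, condition (ii) implies completeness and hence (iii). Finally, (iii) implies (i) by Theorem~\ref{thm.a}.
\end{proof}

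\subsection{One step of the construction}
Theorem~\ref{thm.main} will be deduced from the following statement about compactly supported potentials.

\begin{theorem}\label{thm.step}
Let $u_n\in\calV$ be compactly supported functions such that $\int u_n\,dx=1$ and $\|u_n\|_\infty\to0$. Let $\chi$ be the indicator of a ball centred at the origin, and let $g_*\geq0$, $\gm(\{g_*\})=0$. Then for all $\Lambda$, $m\in\N$ and $\eps>0$ there exists $a>0$ with the following property. Set $v_n=2^dau_n$. For every sufficiently large $n$ there is a non-negative $V\in C_0^\infty(\R^d)$ such that $\|V\|_{C^m}\leq\eps$ and
\begin{align}
\int\nm{\chi\big(R_{V+gv_n}(\cdot+i0)-R_0(\cdot+i0)\big)\chi}\,d\gm(g)&<\eps,
\label{c2}\\
\nm{\Im\chi R_{V+g_*v_n}(\cdot+i0)\chi}&<\eps.
\label{c3}
\end{align}
\end{theorem}

It is essential that $a$ does not depend on $n$. This is why every non-integrable majorant can be used.

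\section{A resonator built from weak potentials}\label{sec.d}

In this section $m\in\N$ and $\eps_0>0$ are fixed. We write $\cs_+=\cos$ and $\cs_-=\sin$.

\subsection{The walls}
We first show that a weak potential can imitate a large box with impenetrable walls.

\begin{lemma}\label{wall}
There exist a sequence of numbers $L\to\infty$, non-negative functions $b_L\in C^\infty(\R)$ vanishing on $[-L,L]$ with $\|b_L\|_{C^m}\leq\eps_0$, and disjoint finite sets $\calP_L^+,\calP_L^-\subset(0,\infty)$ such that:
\begin{enumerate}[\rm (i)]
\item For $p\in\calP_L^\pm$, the operator $-d^2/dt^2+b_L$ has a real normalized eigenfunction with the eigenvalue $p^2$ which equals $c_p\cs_\pm(pt)$ on $[-L,L]$. Moreover, $\max_p|Lc_p^2-1|\to0$.
\item $L^{-1}\#(\calP_L^\pm\cap I)\to|I|/\pi$ for every bounded interval $I\subset(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a non-zero $b_0\in C_0^\infty(0,1)$ with $b_0\geq0$ and $\|b_0\|_{C^m}\leq\eps_0$. Put $b(t)=\sum_{l\geq0}\omega_lb_0(t-l)$, where the $\omega_l$ are independent and uniformly distributed on $[0,1]$. The Lyapunov exponent of this model is positive outside a discrete set of energies \cite{DSS}. By the theorems of Oseledets and Fubini, we can fix a realization $b$ such that for a.e.\ $p>0$ the equation $-\psi''+b\psi=p^2\psi$ has a non-zero solution $\psi_p\in L^2(\R_+)$. It is unique up to a factor. We normalize it by the condition
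$$
\psi_p(t)=\cos(pt-\vartheta(p))\quad\text{for }t\leq0,\qquad\vartheta(p)\in[0,\pi).
$$

Set $b_L(t)=b(|t|-L)$. If $pL+\vartheta(p)$ is an even (resp.\ odd) multiple of $\pi/2$, then $\psi_p(t-L)$ coincides on $[0,L]$, up to a sign, with $\cos pt$ (resp.\ $\sin pt$). Its even (resp.\ odd) continuation from $t\geq0$ is then an eigenfunction, and
\begin{equation}
c_p^{-2}=L+O(p^{-1})+2\|\psi_p\|^2_{L^2(\R_+)}.
\label{d1}
\end{equation}

For $M\geq1$, let $\mathcal K_M$ be the set of $p\in[1/M,M]$ such that $\psi_p$ exists, $\|\psi_p\|_{L^2(\R_+)}\leq M$ and $\vartheta(p)\leq\pi-1/M$. These sets are closed by Fatou's lemma, and they increase to a set of full measure. Green's formula gives
$$
p'\cos\vartheta(p)\sin\vartheta(p')-p\sin\vartheta(p)\cos\vartheta(p')=(p'^2-p^2)\int_0^\infty\psi_p\psi_{p'}\,dt.
$$
Hence $|\sin(\vartheta(p')-\vartheta(p))|\leq C|p'-p|$ on $\mathcal K_M$, and so $\vartheta$ is Lipschitz on $\mathcal K_M$ with some constant $C_M$. We extend it from $\mathcal K_M$ to a Lipschitz function on $\R$ with the same constant.

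Given $n\in\N$, choose $M$ so that the set $\mathcal K=\mathcal K_M\cap(0,n]$ has measure at least $n-1/n$. Let $\calP_L^+$ (resp.\ $\calP_L^-$) consist of those $p\in\mathcal K$ for which $pL+\vartheta(p)$ is an even (resp.\ odd) multiple of $\pi/2$. For $L>C_M$ and any interval $I$ we have
\begin{equation}
\#(\calP_L^\pm\cap I)\leq\pi^{-1}(L+C_M)|I|+1.
\label{d2}
\end{equation}

To get a lower bound, we average over $L$. The functions $L_l(p)=(\pi l/2-\vartheta(p))/p$, $l\in\Z$, satisfy $L_l'=-(L_l+\vartheta')/p$ a.e. For a fixed $p$, the number of $l$ with $L_l(p)\in[s,2s]$ is $2ps/\pi+O(1)$. By the area formula for Lipschitz functions,
$$
\int_s^{2s}\frac{\#\calP_L^++\#\calP_L^-}{L}\,dL
=\int_{\mathcal K}\sum_{l:\,L_l(p)\in[s,2s]}\frac{|L_l(p)+\vartheta'(p)|}{pL_l(p)}\,dp
=\frac{2|\mathcal K|}{\pi}s+o(s)
$$
as $s\to\infty$. So there are arbitrarily large $L$ with
\begin{equation}
\#\calP_L^++\#\calP_L^-\geq2\pi^{-1}L(n-2/n).
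\label{d3}
\end{equation}
As the $n$th term of our sequence we take such an $L\geq n^2(C_M+1)$. In view of \eqref{d1}, we can also require that $|Lc_p^2-1|\leq1/n$. This gives (i). For $I\subset(0,n]$, we subtract from \eqref{d3} the bounds \eqref{d2} for the opposite sign and for the two components of $(0,n]\setminus I$. This yields $L^{-1}\#(\calP_L^\pm\cap I)\geq|I|/\pi-O(1/n)$. Together with \eqref{d2}, it proves (ii).
\end{proof}

From now on $L$ runs over this sequence, and $N=L^{d-1}$. We set
$$
B_L(y)=\sum_{i=2}^ds_i^2b_L(s_ix_i),\qquad s_i\in(1-1/L,1).
$$
Products of the rescaled eigenfunctions from Lemma~\ref{wall} form a finite orthonormal system $\{\phi_j\}$ of eigenfunctions of $-\Delta_y+B_L$. On the cube $[-L,L]^{d-1}$ they are given by
$$
\phi_j(y)=c_j\prod_{i=2}^d\cs_{\nu_{j,i}}(p_{j,i}x_i),\qquad p_j\in\R_+^{d-1},\quad\nu_j\in\{+,-\}^{d-1}.
$$
The eigenvalues $|p_j|^2$ are distinct linear forms in $s_2^2,\dots,s_d^2$. We choose the $s_i$ so that \emph{all the numbers $|p_j|^2$ are distinct}. By Lemma~\ref{wall}, as $L\to\infty$,
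\begin{equation}
\max_j|Nc_j^2-1|\to0,\qquad\frac1N\sum_{j:\,\nu_j=\nu}F(p_j)\to\pi^{1-d}\int_{\R_+^{d-1}}F(p)\,dp
\label{d4}
\end{equation}
for every $\nu$ and every bounded, a.e.\ continuous function $F$ with bounded support.

\subsection{The mirrors}
We use the following case of the Faddeev--Marchenko theorem; see \cite[Section~3.5]{Ma}.

\begin{proposition}\label{FM}
Let $\mathsf r\in C_0^\infty(\R\setminus\{0\})$ satisfy $\mathsf r(-k)=\overline{\mathsf r(k)}$ and $|\mathsf r|<1$. Set
$$
F(s)=\frac1{2\pi}\int_\R\mathsf r(k)e^{iks}\,dk,\qquad F_t(s)=F(2t+s).
$$
Let $\Gamma_t$ be the Hankel operator in $L^2(\R_+)$ with the kernel $F(2t+s+s')$, and let
\begin{equation}
q=-2K',\qquad K(t)=-F(2t)+\big((I+\Gamma_t)^{-1}F_t,F_t\big)_{L^2(\R_+)}.
\label{d5}
\end{equation}
Then $q$ is real, $(1+|t|)q\in L^1(\R)$, and $\mathsf r$ is its right reflection coefficient. That is, if $f_\pm(t,k)$ are the solutions of $-f''+qf=k^2f$ which behave as $e^{\pm ikt}$ at $\pm\infty$, then $f_-$ is proportional to $\overline{f_+}+\mathsf r(k)f_+$.
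\end{proposition}

\begin{lemma}\label{mirror}
Let $r\in C_0^\infty(0,\infty)$ and $|r|<1$. There exist non-negative functions $q_T\in C_0^\infty(\R)$ such that $\|q_T\|_{C^m}\to0$ as $T\to\infty$ and, for every $k>0$, the kernel of $R_{q_T}(k^2+i0)-R_0(k^2+i0)$ equals
\begin{equation}
\frac ik\sum_\pm\frac{\pm r(k)e^{iTk^2}}{1\mp r(k)e^{iTk^2}}\cs_\pm(kt)\cs_\pm(kt')+o(1),\qquad T\to\infty,
\label{d6}
\end{equation}
locally uniformly in $t,t'$.
\end{lemma}

\begin{proof}
Extend $r$ by $r(-k)=\overline{r(k)}$ and apply Proposition~\ref{FM} to $\mathsf r(k)=r(k)e^{iTk|k|}$.

\emph{Step 1: $\|q\|_{C^m}\to0$.} We pass to Fourier transforms, writing $h(s)=(2\pi)^{-1}\int\wh h(k)e^{iks}dk$. Let $P$ be the projection in $L^2(\R;dk/2\pi)$ which corresponds to the restriction to $s>0$, and let $(Jh)(k)=h(-k)$. Put
$$
\Phi(k)=Tk|k|+2kt,\qquad\mathsf a=re^{i\Phi}.
$$
Then $F_t$ becomes $P\mathsf a$, and $\Gamma_t$ becomes the operator $P\mathsf aJ$ on the range of $P$. In particular, $\|\Gamma_t\|\leq\max|r|<1$. Differentiation in $t$ multiplies $\mathsf a$ by $2ik$. Hence each derivative of $K$ is bounded uniformly in $t$ and $T$, and the Neumann series in \eqref{d5} converges uniformly.

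Let $h_0$ be the indicator of a symmetric interval containing $\supp r$. Since $JP=(I-P)J$ and $J\mathsf a=\bar{\mathsf a}J$, we have $(P\mathsf aJ)^2=P\mathsf a(I-P)\bar{\mathsf a}=:D$. Therefore
\begin{equation}
(\Gamma_t^{2l-1}F_t,F_t)=(D^lh_0,\mathsf a),\qquad
(\Gamma_t^{2l}F_t,F_t)=(\bar{\mathsf a}P\mathsf a\,JD^lh_0,h_0).
\label{d7}
\end{equation}
Consider any sequence $(t,T)$ with $T\to\infty$ and $t/T\to\tau\in[-\infty,\infty]$. Along it, $e^{\mp i\Phi}Pe^{\pm i\Phi}$ converges strongly to the multiplication by the indicator of $\{k:\pm(|k|+\tau)<0\}$. To see this, take $h\in C_0^\infty(\R)$ supported in an interval where $k\neq0$ and $|k|+\tau\neq0$. One integration by parts shows that $\int e^{iks\pm i\Phi}h\,dk=O((T+|s|)^{-1})$ on the half-line where $s$ has the sign of $\pm(|k|+\tau)$. Such functions $h$ span a dense set, which proves the claim.

Moreover, $\mathsf a\to0$ weakly and $F(2t)\to0$ by van der Corput's lemma, because $|\Phi''|=2T$ for $k\neq0$. Thus every term in \eqref{d7}, and hence $K(t)$, has a limit which depends only on $\tau$. The number $\tau$ does not change if $t$ is replaced by $t+\delta$. By compactness of $[-\infty,\infty]$, it follows that $\sup_t|K(t+\delta)-K(t)|\to0$ for every $\delta>0$. Since
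$$
|K'(t)|\leq\delta^{-1}|K(t+\delta)-K(t)|+C\delta,
$$
we get $\|q\|_\infty\to0$. Interpolating with the uniform bounds on higher derivatives, we obtain $\|q\|_{C^m}\to0$.

\emph{Step 2: the right half-line.} For $s\geq0$, integration by parts gives $|F(s)|+|F'(s)|\leq C(T+s)^{-3}$. By \eqref{d5}, $|q(t)|\leq C(|F'(2t)|+\|F_t\|_{L^2(\R_+)})$. So $\int_0^\infty|q|\,dt\to0$. Together with Step~1, this implies that $f_+(t,k)\to e^{ikt}$ in $C^1$ on bounded intervals, locally uniformly in $k>0$.

\emph{Step 3: the definition of $q_T$.} Let $\delta_T$ be the least number in $(2\pi/T)\N$ with $\delta_T\geq\|q\|_\infty$. Then $\delta_T\to0$. Choose $\ell_T>3$ so that $\int_{-\infty}^{-\ell_T}|q|\,dt\leq1/T$, and set
$$
q_T(t)=\eta(|t|-\ell_T)\big(\delta_T+(1-\eta(|t|))\,q(-|t|)\big).
$$
This function is even, non-negative, smooth and compactly supported, and $\|q_T\|_{C^m}\to0$.

Let $\psi$ be a solution of $-\psi''+q_T\psi=k^2\psi$ proportional to $e^{-ikt}$ near $-\infty$. On $[-\ell_T,-2]$ it solves the equation with the potential $q$ and the momentum $k_T=(k^2-\delta_T)^{1/2}$. At $t=-\ell_T$, the logarithmic derivatives of both $\psi$ and $f_-(\cdot,k_T)$ equal $-ik+o(1)$. Hence, after normalization, on this interval
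$$
\psi=\varphi+c_T\overline\varphi,\qquad\varphi=\overline{f_+(\cdot,k_T)}+\mathsf r(k_T)f_+(\cdot,k_T),
$$
with constants $c_T\to0$. Put $\zeta=r(k)e^{iTk^2}$. Since $T\delta_T\in2\pi\Z$, we have $\mathsf r(k_T)=\zeta+o(1)$. Using Step~2 at $t=-2$ and the smallness of $q_T$, we obtain
$$
\psi(t)=e^{-ikt}+\zeta e^{ikt}+o(1)
$$
in $C^1$ on bounded intervals. For $t\leq t'$, the kernel of $R_{q_T}(k^2+i0)$ is $\psi(t)\psi(-t')/(2\psi(0)\psi'(0))$. Up to $o(1)$, it equals
$$
\frac i{2k}\Big(\frac{1+\zeta}{1-\zeta}\cos kt\cos kt'+\frac{1-\zeta}{1+\zeta}\sin kt\sin kt'+i\sin k(t'-t)\Big).
$$
The free kernel corresponds to $\zeta=0$, and \eqref{d6} follows.
\end{proof}

\subsection{The resolvent of the resonator}
Let $\lambda\in\Lambda$. We call a channel $j$ \emph{open} if $|p_j|^2<\lambda$. For an open channel we put $k_j=(\lambda-|p_j|^2)^{1/2}$ and, for $\alpha=(j,\pm)$,
$$
e_\alpha(x)=\cs_\pm(k_jx_1)\prod_{i=2}^d\cs_{\nu_{j,i}}(p_{j,i}x_i).
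$$
A \emph{profile} is a piecewise smooth function $r$ with compact support in $(0,\infty)$ and $\sup|r|<1$. Given a profile, a number $T$ and a weight $\varrho$, we set
\begin{equation}
X(\lambda)=\sum_\alpha\xi_\alpha\,(\cdot,\varrho e_\alpha)\varrho e_\alpha,\qquad
\xi_{j,\pm}=\frac{ic_j^2}{k_j}\,\frac{\pm r_j}{1\mp r_j},\qquad r_j=e^{iT\lambda}r(k_j),
\label{d8}
\end{equation}
where the sum is taken over the open channels.

\begin{proposition}\label{cavity}
Let a weight $\varrho$ and $\delta>0$ be given, and let $L$ be sufficiently large. Then for any finite set of profiles there are arbitrarily large $T$ with the following property. For each of these profiles there exists a non-negative $V\in C_0^\infty(\R^d)$ such that
$$
\nm{G_V-G_0-X}\leq\delta,\qquad\|V\|_{C^m}\leq C\eps_0,
$$
where $C$ depends only on $d$ and $m$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{sep}(i) and \ref{meas}(ii), we have $\nm{G_{B_L}-G_0}\leq\delta/6$ for large $L$.

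Let $\Pi$ be the projection onto the orthogonal complement of all functions $f(x_1)\phi_j(y)$. It commutes with $A_{q+B_L}$ for every $q=q(x_1)\in\calV$. Let $\mathbf 1_Y$ be the indicator of a cube $Y\subset\R^{d-1}$ such that $\supp\varrho\subset\R\times Y$. Separating variables and using the heat kernel bound, we get
$$
\|e^{-A_{q+B_L}}\Pi\varrho\|_2^2\leq C(\varrho)\Big(\|e^{\Delta_y}\mathbf 1_Y\|_2^2-\sum_je^{-2|p_j|^2}\|\mathbf 1_Y\phi_j\|^2\Big).
$$
The first term in the brackets equals $|Y|\pi^{1-d}\int_{\R_+^{d-1}}e^{-2|p|^2}dp$. By \eqref{d4} and the identity $\cos^2+\sin^2=1$, the lower limit of the sum is at least the same number. So the left-hand side tends to zero as $L\to\infty$, uniformly in $q$. By Proposition~\ref{weak}, for large $L$ and all $q\in\calV$ the contribution of the second term of \eqref{b1} to $\varrho\Pi R_{q+B_L}(\cdot+i0)\varrho$ is at most $\delta/6$ in the sense of $\nm{\cdot}$. The contributions of the first term for $q$ and for $0$ differ by $O(\|q\|_\infty)$. Thus
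\begin{equation}
\nm{\varrho\Pi\big(R_{q+B_L}(\cdot+i0)-R_{B_L}(\cdot+i0)\big)\varrho}\leq\delta/3+O(\|q\|_\infty).
\label{d9}
\end{equation}
We fix any such $L$ with $Y\subset[-L,L]^{d-1}$.

Multiply each profile by a smooth function with values in $[0,1]$ which vanishes near its singular points and equals $1$ outside a small neighbourhood of them. This changes $X$ only on a set of measure at most $\delta/6$, which does not depend on $T$. So we may assume that the profiles are smooth.

By Dirichlet's approximation theorem, there is a sequence $T\to\infty$ along which $e^{iT|p_j|^2}\to1$ for all $j$. Then $e^{iTk_j^2}=e^{iT\lambda}+o(1)$. Let $q=q_T$ be given by Lemma~\ref{mirror}. On the functions $f(x_1)\phi_j(y)$, the resolvent $R_{q_T+B_L}(z)$ acts as the one-dimensional resolvent $R_{q_T}(z-|p_j|^2)$. If $|p_j|^2>\lambda$, then at $z=\lambda$ it converges in norm to the free one. For open channels we use \eqref{d6}. Hence for all but finitely many $\lambda\in\Lambda$
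$$
\varrho(I-\Pi)\big(R_{q_T+B_L}(\lambda+i0)-R_{B_L}(\lambda+i0)\big)\varrho-X(\lambda)\to0
$$
in norm. Combining this with \eqref{d9} and the two errors $\delta/6$ above, we find that $\nm{G_{q_T+B_L}-G_0-X}<\delta$ for all large $T$ in our sequence and for all the given profiles.

It remains to make the support compact. We multiply the $i$th summand of $B_L$ by $\eta_\ell(x_i)$, and then the whole potential by $\eta_{\ell'}(x)$. By Lemmas~\ref{sep} and \ref{meas}(ii), the inequality persists if first $\ell$ and then $\ell'$ is chosen large. The resulting potential $V$ satisfies $\|V\|_{C^m}\leq C\eps_0$ as soon as $\|q_T\|_{C^m}\leq\eps_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm.step}}\label{sec.e}

We choose $\eps_0$ so that $C\eps_0\leq\eps$ in Proposition~\ref{cavity}. The construction depends on four positive parameters $k_0$, $\gamma$, $\beta$, $\kappa$, where $k_0^2<\min\Lambda$. They will be chosen in Subsection~\ref{sec.e4}. Until then they are fixed, and constants may depend on them. We set
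$$
a=\beta/\kappa,\qquad v_n=2^dau_n,\qquad\varrho=(\chi+v_n)^{1/2},\qquad\theta=v_n/\varrho^2,
$$
with $\theta=0$ where $\varrho=0$. Thus $v_n=\varrho\theta\varrho$ and $0\leq\theta\leq1$. The weight $\varrho$ depends on $n$, but its norms in $L^2$ and $L^\infty$ are bounded.

\subsection{Pair products}
For $\alpha=(j,\pm)$ and $\alpha'=(j',\pm)$ with open channels $j,j'$ and independent signs, put
\begin{gather*}
t_{\alpha\alpha'}=a\delta_{\alpha\alpha'}-\int v_ne_\alpha e_{\alpha'}\,dx,\\
\calE_{n,L}(\lambda)=\frac1N\sum_{\alpha,\alpha':\,j=j'}|t_{\alpha\alpha'}|^2+\frac1{N^2}\sum_{\alpha,\alpha':\,j\neq j'}|t_{\alpha\alpha'}|^2.
\end{gather*}
The conclusion of Theorem~\ref{thm.step} is invariant under rotations, so we may rotate each function $v_n$ as we please.

\begin{lemma}\label{dilute}
\begin{enumerate}[\rm (i)]
\item For every $\lambda\in\Lambda$, we have $\|\theta G_0(\lambda)\|+\|G_0(\lambda)\theta\|\to0$ as $n\to\infty$.
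\item After suitable rotations of the functions $v_n$,
$$
\lim_{n\to\infty}\limsup_{L\to\infty}\int_\Lambda\calE_{n,L}(\lambda)\,d\lambda=0.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $d\geq2$, the operator $R_0(\lambda+i0)$ is the convolution with a locally integrable function which tends to zero at infinity. For any $\delta>0$, we split it into an integrable function and a function bounded by $\delta$. As $\theta\varrho\leq v_n^{1/2}$, both norms are at most
$$
C_\delta\|v_n\|_\infty^{1/2}\|\varrho\|_\infty+\delta\|v_n\|_{L^1}^{1/2}\|\varrho\|_{L^2}.
$$
Now let $n\to\infty$ and then $\delta\to0$.

(ii) Write $\wh v_n(\zeta)=\int v_ne^{-i\zeta x}dx$, so that $\wh v_n(0)=2^da$. Expand $e_\alpha e_{\alpha'}$ into exponentials. For $j=j'$, the constant term is $2^{-d}\delta_{\alpha\alpha'}$, and its contribution cancels $a\delta_{\alpha\alpha'}$. So $t_{\alpha\alpha'}$ is a linear combination, with bounded coefficients, of the values of $\wh v_n$ at the points
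$$
(2\iota_1k_j,2\iota_2p_{j,2},\dots,2\iota_dp_{j,d}),\qquad\iota\in\{0,1,-1\}^d\setminus\{0\}.
$$
For $j\neq j'$, the same is true with the points $(\pm k_j\pm k_{j'},\pm p_{j,2}\pm p_{j',2},\dots)$. By \eqref{d4}, as $L\to\infty$ the sums over $j$, $j'$ turn into integrals over $p$, $p'$. The listed points are non-zero for almost all $p$, $p'$. Hence, by bounded convergence in $\lambda$,
\begin{equation}
\limsup_{L\to\infty}\int_\Lambda\calE_{n,L}\,d\lambda\leq\int|\wh v_n(\zeta)|^2\,d\mathfrak n(\zeta),
\label{e1}
\end{equation}
where $\mathfrak n$ is a finite measure on $\R^d\setminus\{0\}$ which does not depend on $v_n$.

The mean of $|\wh v_n(\zeta)|^2$ over all rotations of $v_n$ is
$$
\iint v_n(x)v_n(x')\,\mathcal J(|\zeta||x-x'|)\,dx\,dx',
$$
where $\mathcal J$ is the Fourier transform of the normalized measure on the unit sphere. Since $d\geq2$, the function $\mathcal J$ tends to zero at infinity. The integral of $v_n(x)v_n(x')$ over $|x-x'|\leq s$ is $O(\|v_n\|_\infty)$ for each $s$. So the mean tends to zero for every $\zeta\neq0$, and it is bounded by $(2^da)^2$. Thus the mean of the right-hand side of \eqref{e1} tends to zero. For each $n$ we choose a rotation for which this mean is not exceeded.
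\end{proof}

\subsection{A random mirror}
Let $Q$ be the least even integer with $Q\geq\kappa N$. Divide $[k_0,(\max\Lambda)^{1/2}]$ into finitely many intervals, on each of which the oscillation of $k^2$ is less than the minimal distance between the numbers $|p_j|^2$. Let $\omega(k)$ be constant on each interval, with independent values uniformly distributed over the $Q$th roots of unity, and let $\omega=0$ elsewhere. We define a random profile by
$$
r(k)=\omega(k)\exp\big(Q^{-1}(-\gamma+ig_*\beta/k)\big).
$$
It has finitely many realizations. For a fixed $\lambda$, only the channels with $k_j\geq k_0$ contribute to \eqref{d8}, and below we consider only these. There are $O(N)$ of them, and the variables $\omega(k_j)$ are independent.

For every $n$ we now choose $L=L(n)\geq n$ so large that Proposition~\ref{cavity} applies with $\delta=1/n$ and, using Lemma~\ref{dilute}(ii), so that
\begin{equation}
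\int_\Lambda\calE_{n,L(n)}\,d\lambda\to0,\qquad n\to\infty.
\label{e2}
\end{equation}
We obtain a non-random number $T\geq n$ and a random non-negative potential $V\in C_0^\infty(\R^d)$ such that, for every realization,
\begin{equation}
\|V\|_{C^m}\leq\eps,\qquad\nm{G_V-G_0-X}\leq1/n.
\label{e3}
\end{equation}

Fix $g\geq0$. If the channels did not interact, the perturbation $gv_n$ would replace $\xi_\alpha$ by $\xi_\alpha/(1+ga\xi_\alpha)$, that is, by
$$
\xi^g_{j,\pm}=\frac{ic_j^2}{k_j}\,\frac{\pm r_j}{1\mp r_j\tau_j},\qquad\tau_j=1-igac_j^2/k_j.
$$
Since $Qac_j^2\to\beta$, the non-random numbers $z_j=(r_j\tau_j)^Q$ satisfy
\begin{equation}
z_j=e^{iQT\lambda}e^{-\gamma+i(g_*-g)\beta/k_j}+o(1),\qquad n\to\infty,
\label{e4}
\end{equation}
uniformly in $j$ and $\lambda$. In particular, $|r_j\tau_j|<1$ for large $n$. So $\xi_\alpha^g$ is well defined, $\xi_\alpha^0=\xi_\alpha$, and
\begin{equation}
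\xi_\alpha-\xi_\alpha^g=ga\,\xi_\alpha\xi_\alpha^g.
\label{e5}
\end{equation}
As $Q$ is even, we have
$$
\xi^g_{j,\pm}=\frac{ic_j^2}{k_j\tau_j(1-z_j)}\sum_{l=1}^Q(\pm r_j\tau_j)^l.
$$
The terms of this sum are orthogonal random variables bounded by $1$, and only the last one has a non-zero mean. Hence for large $n$
\begin{equation}
\E\,\xi^g_{j,\pm}=\frac{ic_j^2}{k_j\tau_j}\,\frac{z_j}{1-z_j}=O(N^{-1}),\qquad
\E|\xi^g_{j,\pm}|^2\leq\frac{2\kappa}{k_0^2(1-e^{-\gamma})^2N}.
\label{e6}
\end{equation}

\subsection{The channels decouple}
Let $X^g$ be defined by \eqref{d8} with $\xi_\alpha^g$ in place of $\xi_\alpha$.

\begin{lemma}\label{decouple}
For every $g\geq0$, we have $\E\nm{G_{V+gv_n}-G_0-X^g}\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
We use the product of the Lebesgue measure on $\Lambda$ and the probability measure. Put $G=G_V$, $G'=G_{V+gv_n}$ and $\wt G=G_0+X^g$. The resolvent identity reads $G'=(I-gG'\theta)G$. It implies $(I-gG'\theta)(I+gG\theta)=I$, and therefore
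\begin{equation}
G'-\wt G=(I-gG'\theta)(G-\wt G-gG\theta\wt G).
\label{e7}
\end{equation}
By Lemma~\ref{meas}(i), the functions $G'$ and $G_0$ are bounded in measure. So are $X$ and $X^g$, because \eqref{e6} and independence give $\E\|X^g\|_2^2\leq C$. Thus it suffices to show that the second factor in \eqref{e7} tends to zero in measure. By \eqref{e3}, we may replace $G$ there by $G_0+X$. By Lemma~\ref{dilute}(i), we may then drop the terms containing $G_0\theta$ or $\theta G_0$. In view of \eqref{e5}, what remains is
$$
X-X^g-gX\theta X^g=g\sum_{\alpha,\alpha'}\xi_\alpha\xi_{\alpha'}^gZ_{\alpha\alpha'},\qquad
Z_{\alpha\alpha'}=t_{\alpha\alpha'}(\cdot,\varrho e_{\alpha'})\varrho e_\alpha.
$$
The operators $Z_{\alpha\alpha'}$ are not random, and $\|Z_{\alpha\alpha'}\|_2\leq C|t_{\alpha\alpha'}|$.

Consider first the terms with $j=j'$. By \eqref{e6}, $\E|\xi_\alpha\xi^g_{\alpha'}|\leq C/N$. There are $O(N)$ such terms, so by the Cauchy--Schwarz inequality the expectation of the norm of their sum is at most $C\calE_{n,L}^{1/2}$.

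For the terms with $j\neq j'$, we fix the two signs and omit them from the notation. We claim that
\begin{equation}
\E\Big\|\sum_{j\neq j'}\xi_j\xi_{j'}^gZ_{jj'}\Big\|_2^2\leq\frac C{N^2}\sum_{j\neq j'}\|Z_{jj'}\|_2^2\leq C\calE_{n,L}.
\label{e8}
\end{equation}
Split each $\xi_j$ and $\xi_{j'}^g$ into its mean and its centred part. By \eqref{e6}, the means and the variances are $O(1/N)$. There are three cases.
\begin{enumerate}[\rm (a)]
\item Both factors are centred. The terms with different unordered pairs $\{j,j'\}$ are orthogonal, and the second moment of each coefficient is $O(N^{-2})$.
\item One factor, say the first, is centred. The sums with different $j$ are orthogonal. By the Cauchy--Schwarz inequality, the $j$th of them contributes at most $CN^{-1}\cdot N^{-1}\sum_{j'}\|Z_{jj'}\|_2^2$.
\item Both factors are means. There are $O(N^2)$ coefficients of size $O(N^{-2})$, and the Cauchy--Schwarz inequality applies directly.
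\end{enumerate}
This proves \eqref{e8}. Hence $\E\|X-X^g-gX\theta X^g\|\leq C\calE_{n,L}^{1/2}$, and it remains to use \eqref{e2}.
\end{proof}

\subsection{The choice of parameters}\label{sec.e4}
Multiplying by $\chi/\varrho\leq1$ on both sides, we deduce from Lemma~\ref{decouple} that
\begin{equation}
\E\nm{\chi\big(R_{V+gv_n}(\cdot+i0)-R_0(\cdot+i0)\big)\chi-Y^g}\to0,
\label{e9}
\end{equation}
where $Y^g=\sum_\alpha\xi^g_\alpha(\cdot,\chi e_\alpha)\chi e_\alpha$. By \eqref{e6} and independence, for large $n$
\begin{equation}
\E\|Y^g-\E Y^g\|_2^2\leq C_0\kappa.
\label{e10}
\end{equation}
Here $C_0$ depends on $k_0$, $\gamma$, $\chi$ and $\Lambda$, \emph{but not on $\beta$, $\kappa$ or $g$}.

Let us compute $\E Y^g$. For $p=(p_2,\dots,p_d)\in\R_+^{d-1}$ with $|p|^2<\lambda$, put $k=(\lambda-|p|^2)^{1/2}$. Let $\Theta(\lambda,p)$ be the self-adjoint operator with the kernel
$$
\pi^{1-d}\chi(x)\chi(x')\cos k(x_1-x_1')\prod_{i=2}^d\cos p_i(x_i-x_i').
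$$
These operators are uniformly bounded. The product of cosines is what one obtains by summing the kernels of the form $e_\alpha(x)e_\alpha(x')$ over all $2^d$ choices of signs. The Fourier transform gives
\begin{equation}
\Im\chi R_0(\lambda+i0)\chi=\frac12\int_{|p|^2<\lambda}\Theta(\lambda,p)\,\frac{dp}k.
\label{e11}
\end{equation}
For $|z|=e^{-\gamma}$ and $s\in\R$, set
$$
M(\lambda,z,s)=i\int_{k\geq k_0}\frac{ze^{is/k}}{1-ze^{is/k}}\,\Theta(\lambda,p)\,\frac{dp}k.
$$
By \eqref{d4}, \eqref{e4} and \eqref{e6}, for every $\lambda$ and $g$,
\begin{equation}
\E Y^g(\lambda)=M\big(\lambda,e^{iQT\lambda-\gamma},(g_*-g)\beta\big)+o(1),\qquad n\to\infty,
\label{e12}
\end{equation}
in norm. We have used that the Riemann sums converge uniformly in $z$, by equicontinuity.

\emph{The choice of $k_0$ and $\gamma$.} Let $g=g_*$, so that $s=0$. By \eqref{e11},
$$
\Im\big(\chi R_0(\lambda+i0)\chi+M(\lambda,z,0)\big)
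=\frac12\int_{k<k_0}\Theta\,\frac{dp}k+\frac{1-|z|^2}{2|1-z|^2}\int_{k\geq k_0}\Theta\,\frac{dp}k.
$$
The function $1/k$ is integrable. So we can choose $k_0$ such that the first term contributes less than $\eps/4$ to $\nm{\cdot}$. In the second term, $z=e^{iQT\lambda-\gamma}$ and $QT\to\infty$. Hence the upper limit of its contribution is at most
$$
\frac{|\Lambda|}{2\pi}\int_0^{2\pi}\min\Big\{1,\frac{C(1-e^{-2\gamma})}{|1-e^{i\varphi-\gamma}|^2}\Big\}\,d\varphi,
$$
where $C$ depends only on $\chi$ and $\Lambda$. This tends to zero as $\gamma\to0$. We choose $\gamma$ so that it is less than $\eps/4$.

\emph{The choice of $\beta$.} Expand the fraction in the definition of $M$ into a geometric series. The image of the measure $dp$ under the map $p\mapsto1/k$ is absolutely continuous. So, by the Riemann--Lebesgue lemma,
$$
M_*(\lambda,s):=\max_{|z|=e^{-\gamma}}\|M(\lambda,z,s)\|\to0,\qquad|s|\to\infty.
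$$
Since $\gm(\{g_*\})=0$, we can choose $\beta$ so large that
$$
\int\nm{M_*(\cdot,(g_*-g)\beta)}\,d\gm(g)<\eps/4.
$$

\emph{The choice of $\kappa$.} We take $\kappa$ so small that $2|\Lambda|(C_0\kappa)^{1/2}<\eps/4$. This fixes $a=\beta/\kappa$.

Now we combine \eqref{e9}, \eqref{e10} and \eqref{e12} and apply Fatou's lemma to the bounded integrands in $g$. We find that the expectation of the sum of the left-hand sides of \eqref{c2} and \eqref{c3} has upper limit less than $\eps$ as $n\to\infty$. So for every large $n$ some realization of $V$ satisfies both inequalities. \qed

\section{Proof of Theorem~\ref{thm.main}}\label{sec.f}

\subsection{A complete metric space}
Fix a sequence of compactly supported functions $f_m$ which is dense in the unit ball of $L^2(\R^d)$. Consider pairs $(U,\sigma)$ of smooth non-negative functions such that $\sigma$ is radial and all the functions $\nabla^lU$, $\jx^l\nabla^l\sigma$ are bounded. For such a pair we set $U_g=U+g\sigma w$ and $\mu_{g,m}=\mu_{U_g,f_m}$. We define the distance between $(U,\sigma)$ and $(U',\sigma')$ as $\sum_m2^{-m}\min\{1,d_m\}$, where
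$$
d_m=\|U-U'\|_{C^m}+\max_{l\leq m}\|\jx^l\nabla^l(\sigma-\sigma')\|_\infty+\int\|\mu_{g,m}-\mu'_{g,m}\|\,d\gm(g).
$$
This metric is complete. Indeed, a Cauchy sequence has a limit with respect to the first two terms. Then the measures $\mu_{g,m}$ converge weakly for every $g$. The third term tends to zero by the lower semicontinuity of the total variation and Fatou's lemma.

Let $\calX_0$ be the set of pairs with compact supports, and let $\calX$ be its closure. All pairs in $\calX$ satisfy \eqref{c1} with $v_0=U$. We shall show that statements (i) and (ii) of Theorem~\ref{thm.main} hold on a countable intersection of open dense subsets of $\calX$. By Baire's theorem, this intersection contains pairs arbitrarily close to $(0,0)$, which proves the theorem.

\subsection{The absolutely continuous operators}
On $\calX_0$, all the operators $A_{U_g}$ are unitarily equivalent to $-\Delta$. Absolute continuity is preserved by limits in total variation. So for \emph{every} pair in $\calX$, the operator $A_{U_g}$ is purely a.c.\ for $\gm$-a.e.\ $g$. Its spectral multiplicity at $\lambda$ is the rank of the infinite matrix formed by the densities at $\lambda$ of the mixed spectral measures of the vectors $f_m$.

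For $n\in\N$, consider the pairs in $\calX$ for which this rank is at least $n$ on a subset of $[0,\infty)\times(0,n)$ of $\gm\times d\lambda$ measure greater than $n-1/n$. This set contains $\calX_0$, and it is open. Indeed, by \eqref{b0} and polarization, convergence in $\calX$ implies convergence of all the densities in $L^1(\gm\times d\lambda)$, and hence a.e.\ along a subsequence. The rank is lower semicontinuous, and Fatou's lemma applies.

On the intersection of these sets, for $\gm$-a.e.\ $g$, the operator $A_{U_g}$ is non-negative, is purely a.c., and has infinite multiplicity a.e.\ on $(0,\infty)$. Therefore it is unitarily equivalent to $-\Delta$. This gives (i).

\subsection{The singular continuous operators}
Let $\mathcal M_n$ be the set of finite positive measures $\mu$ on $[0,\infty)$ with two properties:
\begin{enumerate}[\rm (a)]
\item all atoms of $\mu$ in $[0,n]$ have mass less than $1/n$;
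\item $\mu(C)<2^{-n}$ for some compact set $C\subset[0,n]$ with $|C|>n-2^{-n}$.
\end{enumerate}
Both conditions are open with respect to weak convergence. A measure which belongs to all $\mathcal M_n$ has no atoms. It is also singular, since by the Borel--Cantelli lemma the lower limit of the corresponding sets $C$ has full Lebesgue measure in $[0,\infty)$ and zero $\mu$-measure.

For a given pair, the set of $g$ such that $\mu_{g,m}\in\mathcal M_n$ for all $m,n$ is thus a $G_\delta$ set on which $A_{U_g}$ is purely singular continuous. So (ii) is a consequence of the following assertion.

\begin{lemma}
For all $g_*\in\calS$ and $m,n\in\N$, the open set of pairs with $\mu_{g_*,m}\in\mathcal M_n$ is dense in $\calX$.
\end{lemma}

\begin{proof}
It suffices to approximate a pair $(U,\sigma)\in\calX_0$. Since $w\notin L^1(\R^d)$, we have $\int\eta_\ell w\,dx\to\infty$. So the functions $u_\ell=\eta_\ell w/\int\eta_\ell w\,dx$ satisfy the hypotheses of Theorem~\ref{thm.step}. For $l=2,3,\dots$ we apply this theorem with the ball of radius $l$, the interval $[1/l,l]$, the norm of $C^l$ and $\eps=1/l$. We take $\ell$ so large that, in addition, $2^da/\int\eta_\ell w\,dx\leq1/l$. We obtain potentials $V_l$ and perturbations $\sigma_lw$, where $\sigma_l$ is a multiple of $\eta_\ell$ with a coefficient at most $1/l$. The pairs $(U+V_l,\sigma+\sigma_l)$ belong to $\calX_0$ and converge to $(U,\sigma)$ with respect to the first two terms of the metric.

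Let $f$ be any of the vectors $f_1,f_2,\dots$. As the weight we take the indicator of a fixed ball containing the supports of $U$, $\sigma$ and $f$. Write $V=V_l+g\sigma_lw$. By \eqref{c2} and \eqref{c3}, for every $\Lambda$ we have, as $l\to\infty$,
\begin{align*}
G_V-G_0&\to0&&\text{in the measure $\gm\times d\lambda$ on $[0,\infty)\times\Lambda$},\\
\Im G_V&\to0&&\text{in measure on $\Lambda$, if $g=g_*$}.
\end{align*}
The resolvent identity gives
\begin{align*}
G_{U_g+V}-G_{U_g}&=(I-G_{U_g+V}U_g)(G_V-G_0)(I-U_gG_{U_g}),\\
\Im G_{U_g+V}&=(I-G_{U_g+V}U_g)(\Im G_V)(I-G_{U_g+V}U_g)^*.
\end{align*}
By Lemma~\ref{meas}(i), the outer factors are bounded in measure. So the left-hand sides tend to zero in the same senses.

The measures $\mu_{U_g+V,f}$ and $\mu_{U_g,f}$ are a.c., with the densities $\pi^{-1}\Im(G_{U_g+V}f,f)$ and $\pi^{-1}\Im(G_{U_g}f,f)$, and both have mass $\|f\|^2$. By the first relation and Scheff\'e's lemma,
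$$
\int\|\mu_{U_g+V,f}-\mu_{U_g,f}\|\,d\gm(g)\to0.
$$
Thus $(U+V_l,\sigma+\sigma_l)\to(U,\sigma)$ in $\calX$.

For $g=g_*$ and $f=f_m$, the second relation shows that the density of the a.c.\ measure $\mu_{U_g+V,f}$ tends to zero in measure on $(0,n)$. For large $l$, it is less than $2^{-n}/n$ on a compact subset of $[0,n]$ of measure greater than $n-2^{-n}$. Then this measure belongs to $\mathcal M_n$.
\end{proof}

The proofs of Theorems~\ref{thm.main} and \ref{thm.a} are now complete.

\begin{thebibliography}{00}

\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~H.~Schenker and G.~Stolz, \emph{Moment analysis for localization in random Schr\"odinger operators}, Invent. Math. {\bf 163} (2006), 343--413.

\bibitem{BeYa} S.~Becker and M.~Yang, \emph{Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture}, arXiv:2610.31637.

\bibitem{BSB} J.~Bellissard and H.~Schulz-Baldes, \emph{Subdiffusive quantum transport for 3D Hamiltonians with absolutely continuous spectra}, J. Stat. Phys. {\bf 99} (2000), 587--594.

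\bibitem{BY} M.~Sh.~Birman and D.~R.~Yafaev, \emph{On the trace-class method in potential scattering theory}, Zap. Nauchn. Sem. LOMI {\bf 171} (1989), 12--35; English transl.: J. Soviet Math. {\bf 56} (1991), 2285--2299.

\bibitem{DSS} D.~Damanik, R.~Sims and G.~Stolz, \emph{Localization for one-dimensional, continuum, Bernoulli--Anderson models}, Duke Math. J. {\bf 114} (2002), 59--100.

\bibitem{DZ} P.~Deift and X.~Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. {\bf 137} (1993), 295--368.

\bibitem{Isma} R.~S.~Ismagilov, \emph{On the spectrum of Toeplitz matrices}, Sov. Math. Dokl. {\bf 4} (1963), 462--465.

\bibitem{KL} A.~Kiselev and Y.~Last, \emph{Solutions, spectrum, and dynamics for Schr\"odinger operators on infinite domains}, Duke Math. J. {\bf 102} (2000), 125--150.

\bibitem{Ku} S.~T.~Kuroda, \emph{On a theorem of Weyl--von Neumann}, Proc. Japan Acad. {\bf 34} (1958), 11--15.

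\bibitem{La} Y.~Last, \emph{Destruction of absolutely continuous spectrum by perturbation potentials of bounded variation}, Comm. Math. Phys. {\bf 274} (2007), 243--252.

\bibitem{Ma} V.~A.~Marchenko, \emph{Sturm--Liouville operators and applications}, Birkh\"auser, Basel, 1986.

\bibitem{Pe} D.~B.~Pearson, \emph{Singular continuous measures in scattering theory}, Comm. Math. Phys. {\bf 60} (1978), 13--36.

\bibitem{PY} A.~Pushnitski and D.~Yafaev, \emph{A multichannel scheme in smooth scattering theory}, arXiv:1209.3238.

\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of modern mathematical physics}, Vols.~III and IV, Academic Press, New York, 1979 and 1978.

\bibitem{Si} B.~Simon, \emph{Operators with singular continuous spectrum: I. General operators}, Ann. of Math. {\bf 141} (1995), 131--145.

\bibitem{Y2} D.~R.~Yafaev, \emph{Scattering theory: some old and new problems}, Doc. Math., Extra Volume ICM III (1998), 87--96.

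\bibitem{Y1} D.~R.~Yafaev, \emph{Lectures on scattering theory}, arXiv:math/0403213.

\end{thebibliography}
\end{document}
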